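# Diffusion and Lebesgue spectrum for smooth quasiperiodic cocycles in compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Résumé.** À partir de trois fréquences, nous construisons un ensemble non négligeable de cocycles quasi-périodiques lisses, à valeurs dans un groupe de Lie compact semi-simple, dont les itérés diffusent et dont le spectre est de Lebesgue dans les fibres.

**Abstract.** We study $C^\infty$ cocycles in $\mathbb T^d\times G$, where $G$ is a compact semisimple Lie group and $d\ge3$. For almost every frequency, we prove that a non-negligible set of cocycles, in every homotopy class, is *diffusive*. The derivative of the $n$-th iterate of such a cocycle grows like $\sqrt n$ in $L^2$, with a positive definite diffusion matrix. These cocycles are uniquely ergodic and have countable Lebesgue spectrum in the fibers. They have zero energy and are not almost reducible. Thus the one-frequency classification fails on a set that is not Haar null. The proof is an induction on scales, in which a small smooth perturbation is shown to act on orbits like white noise.

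**Keywords.** Quasiperiodic cocycles, compact semisimple Lie groups, diffusion, Lebesgue spectrum, prevalence.

## 1. Introduction

Let $G$ be a compact connected semisimple Lie group. A smooth quasiperiodic cocycle with $d$ frequencies is a diffeomorphism of $\mathbb T^d\times G$ of the form
$$(\alpha,A):(x,S)\mapsto(x+\alpha,A(x)S),\qquad A\in C^\infty(\mathbb T^d,G).$$
Its $n$-th iterate is $(n\alpha,A_n)$, with $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$. The cocycle is *reducible* if some smooth conjugate $B(\cdot+\alpha)AB^{-1}$ is constant. It is *almost reducible* if its conjugates come arbitrarily $C^\infty$-close to constants. Its *energy* is $\lim\frac1n\|dA_n\|_{L^2}$.

Close to constants and for Diophantine $\alpha$, the theory is the same for all $d$. Every cocycle is almost reducible [Kri99a, Kar16], and in typical analytic families almost every cocycle is reducible [Kri99b]. For $SO(3)$ and $SU(2)$, generic cocycles are uniquely ergodic [Eli02] and weakly mixing in the fibers [Kar18].

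Far from constants, the case $d=1$ was settled for almost every $\alpha$ by R. Krikorian [Kri01], K. Frączek [Frą04] and N. Karaliolios [Kar16]; see also [HPZ23]. Up to iteration, only two behaviours occur. Either the cocycle is almost reducible, or it has positive energy, in which case its derivatives grow linearly and it is not ergodic. The proofs use continued fractions. They leave open what a typical cocycle looks like when there are more frequencies.

We show that for $d\ge3$ a third behaviour appears. For a unitary representation $\pi$ of $G$, define on $L^2(\mathbb T^d,V_\pi)$ the unitary operator
$$U_\pi f(x)=\pi(A(x))^{-1}f(x+\alpha).$$

**Definition 1.1.** The cocycle $(\alpha,A)$ is *diffusive* if both of the following hold.

1. There is a positive definite quadratic form $\mathcal D$ on $\mathbb R^d$ such that, for all $e\in\mathbb R^d$,
$$\frac1n\int_{\mathbb T^d}|\partial_eA_n|^2\,dx\longrightarrow\mathcal D(e).$$
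2. For every non-trivial irreducible $\pi$ and every smooth $f$, the spectral measure of $f$ under $U_\pi$ has a continuous density.

A Borel subset of the group $C^\infty(\mathbb T^d,G)$ is *Haar null* if some probability measure vanishes on all its two-sided translates. Its complement is then *prevalent* [Chr72, HSY92].

**Theorem 1.2.** Let $d\ge3$. For almost every $\alpha\in\mathbb T^d$, the diffusive cocycles over $\alpha$ form a set that is not Haar null, in each homotopy class. More precisely, let $\mathfrak m$ be any Borel probability measure on $C^\infty(\mathbb T^d,G)$ and let $\eta>0$. There is a smooth $B$, homotopic to a constant, such that
$$\mathfrak m\{A:\ (\alpha,AB)\text{ is diffusive}\}\ge1-\eta .$$

The map $B$ is obtained from an explicit product of independent Gaussian fields (Theorem 3.1).

**Corollary 1.3.** For almost every $\alpha$, a diffusive cocycle is uniquely ergodic and has countable Lebesgue spectrum on the orthogonal complement of $L^2(\mathbb T^d)$. It has zero energy and is not almost reducible. In particular, for $d\ge3$ reducibility is not prevalent among cocycles homotopic to constants, and neither is the alternative "almost reducible or of positive energy".

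To our knowledge, Lebesgue spectrum for smooth cocycles over Diophantine translations had been obtained only from a non-zero degree, as in [ILR93, Frą04]. For semisimple $G$ that mechanism excludes ergodicity.

In Fourier variables, $U_\pi$ is a quasiperiodic operator on $\mathbb Z^d$. Reducibility means that it is localized, and condition 1 says that its mean square displacement grows linearly. Theorem 1.2 therefore exhibits a metallic phase in a quasiperiodic model. Such a phase has long been predicted for related driven systems [CGS89]; see [CMC18] for the Fourier picture. For the Anderson model, diffusion on long finite time scales is proved in [ESY08], and absolutely continuous spectrum in [OAI26]. For potentials that are Markovian in time, diffusion is proved in [KS09]. These works have new randomness at every site or at every time. Here, smoothness leaves only $n^{o(1)}$ random parameters that matter up to time $n$.

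We do not decide whether diffusive cocycles fill an open set, so the *density* of reducible cocycles for $d\ge2$ is not settled here. The case $d=2$ and the analytic category are not covered either.

The argument is as follows. A perturbation of size $t^{-1/2}$ needs time $t$ to act. Suppose that the cocycle has diffused up to that time. Seen in the frame carried by the cocycle, a smooth Gaussian perturbation of this size is then close to white noise. White noise prolongs the diffusion to a larger time, where a smaller perturbation takes over. The arithmetic enters at one point. Two orbits at distance $r$ separate in time $r^{-2}$, whereas an orbit needs time about $r^{-d}$ to come back within distance $r$ of itself. So $d>2$ is exactly what the argument needs.

The exclusion of bad samples at each scale is in the spirit of [BC85]. We also use Gaussian interpolation [Sle62, Tal11], a dyadic form of Young's integral [You36], and the hypocoercivity mechanism [Vil09].

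## 2. Basic definitions and tools

### 2.1. Calculus in Lie groups

The Lie algebra $\mathfrak g$ carries the Cartan–Killing scalar product, and $G$ the associated metric. The letter $\mathfrak s$ denotes a simple ideal, and a superscript $\mathfrak s$ the projection on it. We identify $\operatorname{End}(\mathfrak g)$ with $\mathfrak g\otimes\mathfrak g$. Unitary representations are viewed as real orthogonal ones when convenient.

Put $x_n=x+n\alpha$, $a=A^{-1}dA$ and $R_n(x)=\operatorname{Ad}(A_n(x))^{-1}$. Then
$$R_{m+n}(x)=R_m(x)R_n(x_m),\qquad Y_n(x):=A_n^{-1}dA_n=\sum_{m<n}R_m(x)a(x_m).\tag{2.1}$$
By the first identity, an estimate for sums over $[0,n)$ that holds at all base points holds over every interval of length $n$.

Let $\tilde A=Ae^F$. Along the orbit of $x$, define
$$X_n=R_nF(x_n),\qquad h_0=1,\qquad h_{n+1}=e^{X_n}h_n,\qquad u_n=\operatorname{Ad}(h_n)^{-1}\phi(\operatorname{ad}X_n),$$
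where $\phi(z)=(1-e^{-z})/z$. Then
$$\tilde A_n=A_nh_n,\qquad\tilde R_n=\operatorname{Ad}(h_n)^{-1}R_n,\tag{2.2}$$
$$\tilde Y_n=\sum_{m<n}\operatorname{Ad}(h_{m+1})^{-1}R_ma(x_m)+\sum_{m<n}u_mR_m\,dF(x_m).\tag{2.3}$$

### 2.2. Dyadic norms

The two halves of a dyadic interval of integers $I$ are denoted by $I_-$ and $I_+$. For a sequence $y$ in a Hilbert space, put
$$y_I=\sum_{n\in I}y_n,\qquad\|y\|_I^2=\sum_{I'\subset I\text{ dyadic}}|y_{I'}|^2 .$$
For an array $(y_{nn'})$, the norm $\|y\|_{I\times I'}$ is defined in the same way, with dyadic rectangles. The next two lemmas are proved in the appendix.

**Lemma 2.1.** Let $I$ be dyadic and let $l=\log_2(2|I|)$.

(a) For a bilinear map $\beta$ of norm at most $1$,
$$\Big|\sum_{m<n}\beta(y_m,z_n)\Big|\le\|y\|\|z\|,\qquad\Big|\sum_{m<n,\ m'<n'}\beta(y_{mm'},z_{nn'})\Big|\le\|y\|\|z\|.$$

(b) Let $v_n$ be operators with $|v_n|\le1$ and $|v_m-v_n|\le H|m-n|^{1/2}$. Then $\|(v_ny_n)\|_I\le(1+Hl|I|^{1/2})\|y\|_I$. The same holds in each index of an array.

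(c) Suppose that $y$ is supported on an interval of length $n$, and that $|y_{I'}|\le B|I'|^{1/2}$ for all intervals $I'\subset I$. Then $\|y\|_I\le B\sqrt{ln}$. If $y$ is placed on a diagonal $m'=m+\sigma$ of a dyadic square of side $|I|$, the resulting array has norm at most $Bl\sqrt n$.

**Lemma 2.2.** Let $L$ be large and $\log_2T\le2L$. If $|X_I|\le\lambda L|I|^{1/2}$ for all dyadic $I\subset[0,T)$, then $\operatorname{dist}(h_m,h_n)\le C\lambda L^3|m-n|^{1/2}$.

### 2.3. Arithmetics and Gaussian fields

Let $\|\cdot\|$ also denote the distance to $0$ in $\mathbb T^d$. We assume that
$$\|n\alpha\|\ge\gamma|n|^{-\kappa}\quad(n\ne0),\qquad\text{for some }\gamma>0\text{ and }\tfrac14<\kappa<\tfrac12 .\tag{2.4}$$
For $d\ge3$ this holds for almost every $\alpha$, by the Borel–Cantelli lemma.

Fix $W=\varphi*\varphi$, where $\varphi\ge0$ is smooth, radial, supported in the ball of radius $1/2$ of $\mathbb R^d$, and $\int\varphi^2=1$. Thus $W$ is positive definite, is supported in the unit ball, and satisfies $0\le W\le W(0)=1$.

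A *field of amplitude $\lambda$ and frequency $K>2$* is a centred Gaussian map $F:\mathbb T^d\to\mathfrak g$ with covariance $\lambda^2W(K(x-x'))\,\mathrm{Id}$. It is almost surely smooth. Fernique's theorem, applied on balls of radius $1/K$, gives
$$\mathbb P\big(\|F\|_{C^k}>\lambda K^kL\big)\le C_kK^de^{-c_kL^2}.\tag{2.5}$$

## 3. Statement of the main theorem and plan of the proof

Fix $\kappa<\kappa_0<\kappa_1<1/2$ and let $\varepsilon=(1/\kappa_0-1/\kappa_1)/20$. Given a large integer $J$, put
$$t_j=2^{j^3},\qquad K_*=t_J^{\kappa_0},\qquad K_j=t_J^{\kappa_1}2^{j^{5/2}}\quad(j\ge J).$$
Let $F_*,F_J,F_{J+1},\dots$ be independent fields. The field $F_*$ has amplitude $1$ and frequency $K_*$. The field $F_j$ has amplitude $t_j^{-1/2}$ and frequency $K_j$. Since $K_j=t_j^{o(1)}$ as $j\to\infty$, (2.5) shows that
$$\mathbf B=e^{F_*}e^{F_J}e^{F_{J+1}}\cdots$$
converges almost surely in $C^\infty$. It is homotopic to a constant.

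**Theorem 3.1.** Assume (2.4) and let $b_0>0$. If $J$ is large enough, then for every smooth $A^0$ with $\|A^0\|_{C^2}\le b_0$, the cocycle $(\alpha,A^0\mathbf B)$ is diffusive with probability at least $1-3/t_J$.

### 3.1. Choice of constants

At step $j\ge J$ we write
$$t=t_j,\quad\lambda=t^{-1/2},\quad K=K_j,\quad L=j^3,\quad M=2^{j^2},\quad T=M^5t,\quad\Lambda=\Lambda_j=(j!)^{C_0}.$$
We also put $S_j=j^6t_j$, and we let $N_j$ be the least power of $2$ not smaller than $t_j\Lambda_j^7$.

Exponents in factors $L^C$ will be absolute constants. We choose $C_0$ so that $L^C\Lambda_j\le\Lambda_{j+1}/2$ for all these exponents. For any fixed $C,c>0$ and $J$ large,
$$L^C\le\Lambda,\qquad\Lambda^C\le M,\qquad M^C\le\min(K^c,t^c),\qquad M^3t\le t_{j+1}\le M^4t,\qquad4N_{j+1}\le T.$$
Moreover $\lambda K\le t^{-c}$ and $\lambda K^2\le t^{-c}K_*^2$ for some $c>0$.

A quantity is *negligible* if it is $O(t^{-p})$ for every $p$, uniformly in $j$, in $J$ and in the data. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We may intersect $t^C$ such events.

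The quantities that we estimate are Lipschitz in their continuous parameters, such as base points, with constants at most $t^C$. It therefore suffices to estimate them, with a small margin, for each fixed value of these parameters, and then to use a net.

### 3.2. The inductive hypothesis

Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi(u)=\chi_0(u)-\chi_0(2u)$. For $\rho$ a negative power of $2$, let $\ell_\rho=\rho^{-1/\kappa_0}$. Let $\mathcal W_\rho$ be the set of non-zero kernels
$$w(v)=f(K_iv)\,\chi(\|v\|/\rho),\qquad i\ge J,\quad f\in\{W,\partial_1^2W,\dots,\partial_d^2W\}.$$
Such a kernel is supported in $\rho/2\le\|v\|\le2\rho$, and it can be non-zero only if $\rho\le2/K_i$. Finally, let $r_j=\min(2t_{j-1}^{-\kappa_0},K_J^{-1})$.

The constant $D>0$ below depends only on $G$ and $W$, and is fixed in §6.1. We say that $A$ satisfies $(H_j)$ if the following hold for all $x,x'\in\mathbb T^d$.

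**(H1)** $|\nabla a|\le\Lambda_j^2K_*^2$, and $|Y_n(x)|\le\Lambda_jK_*\sqrt n$ for $n\le t_j$.

**(H2)** For every simple ideal $\mathfrak s$, every unit vector $e$ and every $s\le S_j$,
$$\frac1{N_j}\sum_{m<N_j}|Y_s^{\mathfrak s}(x_m)e|^2\ge D\Big(1+\frac1j\Big)K_*^2\,s .$$

**(H3)** If $0<r=\|x-x'\|\le r_j$ and $n\le t_j$, then
$$\Big|\sum_{m<n}R_m(x)R_m(x')^{-1}\Big|^2\le t_j^{\varepsilon}\max(r^{-2},t_J)\,n .$$

**(H4)** If $w\in\mathcal W_\rho$ and $s$ is a power of $2$ with $\ell_\rho\le s\le t_j$, then
$$\big\|\big(w(x_m-x'_{m'})R_m(x)R_{m'}(x')^{-1}\big)_{m,m'}\big\|_{[0,s)^2}\le\Lambda_j\rho^{\varepsilon}s .$$

**Proposition 3.2.** Let $J$ be large.

(a) The map $A^0e^{F_*}$ satisfies $(H_J)$ w.o.p.

(b) If $A$ satisfies $(H_j)$, then $Ae^{F_j}$ satisfies $(H_{j+1})$ w.o.p.

### 3.3. Plan of the proof

Conditions (H1) and (H2) express diffusion up to time $t_j$. Condition (H3) says that nearby orbits separate. Condition (H4) says that the covariances of all the fields still to be added almost cancel in the moving frame.

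In §4 we use (H4) to replace $F_j$ by white noise, and in §5 we estimate the white noise model. In §6 we close the induction: (H1) and (H2) yield (H3), and (H3) yields (H4) for the kernels that become relevant at the new scale. In §7 we pass to the limit.

## 4. Comparison with white noise

### 4.1. Notation

In §§4–5, $A$ is a fixed map satisfying $(H_j)$, and $F=F_j$. We fix two points $x,x'$, possibly equal. Primes refer to the orbit of $x'$, and times lie in $[0,T)$. The *blocks* are the intervals $I_k=[kt,(k+1)t)$. By the triangle inequality, every array satisfies
$$\|y\|_{[0,T)^2}\le M^C\max_{k,k'}\|y\|_{I_k\times I_{k'}}.\tag{4.1}$$
Since $\kappa_0>\kappa$, (2.4) gives:
$$\text{at most one }|\sigma|\le T\text{ satisfies }\|x-x'-\sigma\alpha\|\le2t^{-\kappa_0}.\tag{4.2}$$

Let $\rho_*$ be the least power of $2$ not smaller than $t^{-\kappa_0}$, and put
$$W^0(v)=W(Kv)\chi_0(2\|v\|/\rho_*).$$
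In the *white model*, the vectors $F(x_m),F(x'_m)$ are replaced by Gaussian vectors with covariance kernel $\lambda^2W^0$. The original model is called the *true model*.

By (4.2), in the white model the vectors on each orbit are independent, with law $N(0,\lambda^2\mathrm{Id})$. The only correlations are between $F(x_m)$ and $F(x'_{m+\sigma})$, for one shift $\sigma$ and with one coefficient $\tau\in[0,1]$. If there is no such shift, we take $\sigma=\tau=0$. In particular, the pairs $(X_m,X'_{m+\sigma})$ are independent.

### 4.2. Synopsis of the section

The result of this section is that tail estimates pass from the white model to the true one. For fixed representations $\pi,\pi'$ and a deterministic array $y$ with values in $V_\pi\otimes V_{\pi'}$, put
$$\tilde y_{nn'}=\big(\pi(h_n)^{-1}\otimes\pi'(h'_{n'})^{-1}\big)y_{nn'},\qquad Z(y)=\sum_{n,n'}\tilde y_{nn'}.$$

**Proposition 4.1.** Fix $p>0$. Let $\zeta$ be a unit vector and $z\in\mathbb R$. If $\langle\zeta,Z(y)\rangle\le z$ w.o.p. in the white model, then w.o.p. in the true model
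$$\langle\zeta,Z(y)\rangle\le z+M^{-p}\|y\|_{[0,T)^2}.$$

Bounds on $|Z(y)|$ transfer by letting $\pm\zeta$ run through a basis. Sums along a single orbit are the case where $\pi'$ is trivial and $y$ is supported on $n'=0$.

### 4.3. A priori estimates

The difference between the covariances of $X_m$ and $X'_{m'}$ in the two models is $\lambda^2b_{mm'}$, where
$$b_{mm'}=\big(W(K\,\cdot)-W^0\big)(x_m-x'_{m'})\,R_m(x)R_{m'}(x')^{-1}.$$
Put $\delta=\Lambda K^{-\varepsilon}$. This is smaller than any fixed negative power of $M$.

**Lemma 4.2.**

(a) $\|b\|_{[0,T)^2}\le M^C\delta t$. If $x'=x$, then $b_{mm}=0$ and $\|b\|_{I_-\times I_+}\le M^C\delta|I|$ for every dyadic $I$.

(b) Consider either model, or a Gaussian model whose covariance is a convex combination of the two. Then w.o.p. the sequences $\pi(h_n)^{-1}$ and $u_n$ satisfy the hypothesis of Lemma 2.1(b) with $H=C\lambda L^3$. Multiplication by them therefore costs a factor $L^C$ on a block and $M^C$ on $[0,T)$.

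(c) In the true model, w.o.p., every interval $I$ satisfies
$$\Big|\sum_{m\in I}u_mR_m\,dF(x_m)\Big|\le t^{-c}|I|^{1/2}.$$

*Proof.* (a) The kernel $W(K\cdot)-W^0$ is a sum of elements of $\mathcal W_\rho$, one for each $\rho_*\le\rho\le2/K$. For these $\rho$ we have $\ell_\rho\le t$. So (H4) bounds the norm of $b$ on each pair of blocks by $C\delta t$, and (4.1) gives the first claim. The same argument gives the second claim when $|I|>2t$.

Let now $x'=x$ and $|I|\le2t$. A kernel of $\mathcal W_\rho$ contributes on $I_-\times I_+$ only if $\gamma|I|^{-\kappa}\le2\rho$. This implies $|I|/2\ge\ell_\rho$, so (H4) applies with $s=|I|/2$.

(b) Take $x'=x$. For dyadic $I$, in the true model,
$$\mathbb E|X_I|^2=\lambda^2\Big(|I|\dim\mathfrak g+2\sum_{I'\subset I}\operatorname{tr}b_{I'_-\times I'_+}\Big)\le C\lambda^2|I|.$$
The same bound holds in the other models. Hence w.o.p. $|X_I|\le\lambda L|I|^{1/2}$ for all dyadic $I$. Apply Lemma 2.2, and note that $|\phi(\operatorname{ad}X_n)|\le1$ and $|\phi(\operatorname{ad}X_n)-1|\le C\lambda L$.

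(c) The field $\partial_iF$ has covariance kernel $-\lambda^2K^2(\partial_i^2W)(K\cdot)$, which is also covered by (H4). As in (a) and (b), w.o.p. the sum of $R_m\,dF(x_m)$ over any interval $I$ is at most $C\lambda KL|I|^{1/2}$. By Lemma 2.1(b) and (c), the sum in the statement is at most $M^C\lambda K|I|^{1/2}$. ∎

### 4.4. Proof of Proposition 4.1

We may assume that $\|y\|=1$. Write $Z$ for the scalar $\langle\zeta,Z(y)\rangle$, and put
$$\eta=M^{-p}L^{-2},\qquad\psi(u)=\frac1{1+e^{-u}},\qquad\Psi=\psi\Big(\frac{Z-z}\eta-L^2\Big).$$
We have $|\psi'|,|\psi''|\le\psi$. The expectation of $\Psi$ is negligible in the white model, and $\Psi\ge1/2$ when $Z>z+M^{-p}$. So it suffices to show that $\mathbb E\Psi$ is negligible in the true model.

Take the two models independent, and let $\mathbb E_s$ refer to the variables $\sqrt s\,X^{\rm true}+\sqrt{1-s}\,X^{\rm white}$, on both orbits. Gaussian integration by parts gives
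$$\frac d{ds}\mathbb E_s\Psi=\frac{\lambda^2}2\,\mathbb E_s\sum\Big\langle b_{mm'},\ \frac{\psi''}{\eta^2}\,\partial_mZ\otimes\partial_{m'}Z+\frac{\psi'}{\eta}\,\partial_m\partial_{m'}Z\Big\rangle.\tag{4.3}$$
The sum runs over the four ordered pairs of orbits, each with its own array $b$, and over $m,m'$. No variable is differentiated twice, since $b_{mm}=0$ on a single orbit.

The derivative of $\pi(h_n)^{-1}$ with respect to $X_m$, in the direction $\xi$, is
$$-\mathbf 1_{n>m}\,\pi(u_m\xi)\,\pi(h_n)^{-1}.$$
For $m<m'$, the second derivative in the directions $\xi,\xi'$ is
$$\mathbf 1_{n>m'}\,\pi(u_m\xi)\pi(u_{m'}\xi')\,\pi(h_n)^{-1}.$$

Let $\tilde b_{mm'}=(u_m\otimes u_{m'})b_{mm'}$, each factor $u$ being taken on the relevant orbit. On the event of Lemma 4.2(b), we have $\|\tilde y\|\le M^C$, and $\tilde b$ satisfies the bounds of Lemma 4.2(a). Put $z_n=\sum_{n'}\tilde y_{nn'}$, so that $\|z\|\le\|\tilde y\|$, and similarly for the second orbit. Three kinds of terms appear in (4.3).

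*Products of first derivatives.* Each sum has the form
$$\sum_{m<n,\ m'<n'}\beta(\tilde b_{mm'},z_n\otimes z_{n'})$$
with $\beta$ bounded and bilinear. By Lemma 2.1(a), it is at most $C\|\tilde b\|\|\tilde y\|^2\le M^C\delta t$.

*Second derivatives on different orbits.* Each sum has the form
$$\sum_{m<n,\ m'<n'}\beta(\tilde b_{mm'},\tilde y_{nn'}),$$
and is at most $M^C\delta t$ for the same reason.

*Second derivatives on the same orbit.* Each sum has the form $\sum_{m'<n}\beta(c_{m'},z_n)$, where $c_{m'}=\sum_{m<m'}\tilde b_{mm'}$. For dyadic $I$,
$$c_I=\tilde b_{[0,\min I)\times I}+\sum_{I'\subset I}\tilde b_{I'_-\times I'_+}.$$
The interval $[0,\min I)$ is a union of at most $2L$ dyadic intervals. So the squares of the first terms, summed over $I$, are at most $2L\|\tilde b\|^2$. The second term is at most $M^C\delta|I|$, and $\sum_I|I|^2\le2T^2$. Hence $\|c\|\le M^C\delta t$, and Lemma 2.1(a) applies again.

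On the good event, the integrand of (4.3) is therefore at most $\lambda^2t\,\eta^{-2}M^C\delta\,\Psi\le\Psi$. Everywhere, it is at most $t^C$. Thus $\frac d{ds}\mathbb E_s\Psi$ is at most $\mathbb E_s\Psi$ plus a negligible term, and Gronwall's lemma concludes. ∎

## 5. Estimates derived from the white model

### 5.1. Square-root cancellation

Let $\pi$ be non-trivial and irreducible. In the white model, Schur's lemma and Taylor's formula give
$$\mathbb E\,\pi(e^{X_n})=\mu\,\mathrm{Id},\qquad c/t\le1-\mu\le C/t.\tag{5.1}$$

**Lemma 5.1.** Let $(\omega_n)_{n\in\mathbb Z}$ be independent. Let $g_n=g_n(\omega_n)$ be orthogonal matrices, and put $H_n=g_0\cdots g_{n-1}$. Let $\ell,q\le T$ be positive integers such that $\mathbb E\,g_n\cdots g_{n+q\ell-1}$ is negligible for all $n$.

For $0\le k<T/\ell$, let $Z_k$ be a vector depending only on the $\omega_n$ with $n<(k-q)\ell$ or $k\ell\le n<(k+1)\ell$. Suppose that $|Z_k|\le B_k$ w.o.p. Then w.o.p.
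$$\Big|\sum_kH_{k\ell}Z_k\Big|\le CLq\Big(\sum_kB_k^2\Big)^{1/2}.$$

*Proof.* Replace $Z_k$ by $0$ when its bound fails. The terms with $k<q$ are handled by the Cauchy–Schwarz inequality.

Split the other terms into residue classes modulo $q+1$. The product $g_{(k-q)\ell}\cdots g_{k\ell-1}$ is independent of $(H_{(k-q)\ell},Z_k)$. So, given the $\omega_n$ with $n<(k-q)\ell$, the $k$-th term has a conditional mean that is negligible compared with $B_k$. These variables determine all earlier terms of the class. Apply Azuma's inequality in each class. ∎

**Proposition 5.2.** Let $\pi,\pi'$ have no invariant vectors. The following hold w.o.p. in both models.

(a) If a deterministic sequence satisfies $|y_I|\le B|I|^{1/2}$ for all intervals with $|I|\le t$, then for all intervals $I$,
$$\Big|\sum_{n\in I}\pi(h_n)^{-1}y_n\Big|\le L^CB|I|^{1/2}.$$

(b) For a deterministic array $y$, let $B_{kk'}=\|y\|_{I_k\times I_{k'}}$. Call $(k,k')$ *close* if $|kt+\sigma-k't|\le(L^2+2)t$. Then
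$$|Z(y)|\le L^C\Big[\Big(\sum B_{kk'}^2\Big)^{1/2}+\sum_{\rm close}B_{kk'}\Big].$$

*Proof.* By Proposition 4.1 and (4.1), it suffices to treat the white model. By (5.1), Lemma 5.1 is available with $g_n=\pi(e^{-X_n})$, $\ell=t$ and $q=L^2$.

(a) Take $Z_k=\sum_{n\in I\cap I_k}\pi(h_{kt}h_n^{-1})y_n$. This vector depends only on the noise in $I_k$. By Lemmas 4.2(b) and 2.1(c), w.o.p. $|Z_k|\le L^CB|I\cap I_k|^{1/2}$.

(b) Write
$$Z(y)=\sum_{k,k'}\big(\pi(h_{kt})^{-1}\otimes\pi'(h'_{k't})^{-1}\big)Z_{kk'}.$$
Here $Z_{kk'}$ depends only on $X|_{I_k}$ and $X'|_{I_{k'}}$, and $|Z_{kk'}|\le L^CB_{kk'}$ w.o.p. Replace $Z_{kk'}$ by $0$ when this fails. The close pairs are bounded term by term.

By symmetry, it remains to treat the pairs with $k't>kt+\sigma+(L^2+2)t$. For fixed $k'$, let
$$Z'_{k'}=\sum_k(\pi(h_{kt})^{-1}\otimes1)Z_{kk'},$$
the sum being over these $k$. The variables $X_n$ involved are independent of $X'|_{I_{k'}}$. Condition on the latter and apply Lemma 5.1. This gives $|Z'_{k'}|\le L^C(\sum_kB_{kk'}^2)^{1/2}$ w.o.p.

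Now apply Lemma 5.1 to the sum over $k'$, with $\omega_n=(X_{n-\sigma},X'_n)$ and $g_n=1\otimes\pi'(e^{-X'_n})$. The vectors $Z'_{k'}$ have the required dependence. ∎

### 5.2. Quadratic means

The next estimate has a small additive error instead of a factor $L^C$. This is what preserves the diffusion constant.

**Proposition 5.3.** Let $\pi$ be non-trivial and irreducible, and let $y$ be as in Proposition 5.2(a). Let $s\le S_{j+1}$ and $N=N_{j+1}$. Put
$$Q=\frac1{Ns}\sum_{m<N}\Big|\sum_{m<n\le m+s}\pi(h_n)^{-1}y_n\Big|^2,\qquad\bar Q=\frac1{Ns}\sum_{m<N}\ \sum_{m<n,n'\le m+s}\mu^{|n-n'|}\langle y_n,y_{n'}\rangle .$$
Then w.o.p. in the true model, $|Q-\bar Q|\le B^2\Lambda^{-3}$.

*Proof.* In the white model, $\mathbb EQ=\bar Q$ by (5.1). The quantity $Q$ is an average of $N$ terms, and the $m$-th term depends only on the $X_n$ with $m<n\le m+s$. Each term is at most $L^CB^2$ w.o.p., and at most $t^CB^2$ always.

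Truncate the terms, split them into residue classes modulo $s$, and apply Hoeffding's inequality in each class. We obtain w.o.p.
$$|Q-\bar Q|\le L^CB^2\sqrt{s/N}\le\tfrac12B^2\Lambda^{-3}.$$

Now take $x'=x$ and $\pi'=\pi$. Then $Q$ is the trace of $Z(\hat y)$, where
$$\hat y=\frac1{Ns}\sum_{m<N}(y\mathbf 1_{(m,m+s]})\otimes(y\mathbf 1_{(m,m+s]}),\qquad\|\hat y\|\le M^CB^2.$$
Apply Proposition 4.1 with both signs and with $p$ large. ∎

### 5.3. Separation of nearby orbits

Suppose that $x'=x+v$, with $r=|v|$ satisfying $t^{-1/2}\le r\le r_{j+1}$. By (4.2), $\sigma=0$. Fix a simple ideal $\mathfrak s$. On $\operatorname{End}(\mathfrak s)$, put
$$O_n=R_n(x)R_n(x')^{-1}|_{\mathfrak s},\qquad g_nw=\operatorname{Ad}(e^{-X_n})\,w\operatorname{Ad}(e^{X'_n}).$$
By (2.2), the perturbed version of $O_n$ is $g_0\cdots g_{n-1}O_n$.

The noise may be almost the same on the two orbits. In that case $g_n$ almost fixes the line $\mathbb RO_n$. We gain because this line moves with $n$.

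**Lemma 5.4.** In the white model, $\|\mathbb E\,g_n\cdots g_{n+2N_j-1}\|\le2^{-1/2}$ for all $n$.

*Proof.* We may take $n=0$. Write $N=N_j$.

*Step 1: the line moves.* Let $s=\lfloor(\Lambda^3K_*r)^{-2}\rfloor$. Since $r\le t_J^{-\kappa_1}$ and $r\le2t^{-\kappa_0}$, we have
$$K_*r\le r^{1-\kappa_0/\kappa_1}\le t^{-c}.$$
Together with $r^{-2}\le t$, this gives $1\le s\le t$.

Put $y_m=R_ma(x_m)$. Differentiating (2.1), we find
$$\nabla Y_s=\sum_{m<s}R_m\nabla a(x_m)-\sum_{m<n<s}[y_m,y_n].$$
By (H1) and Lemma 2.1, $|\nabla Y_s|\le CL\Lambda^2K_*^2s$. Also $|Y_sv|\le\Lambda^{-2}$. Taylor's formula then gives
$$A_s(x_n)^{-1}A_s(x_n+v)=\exp\big(Y_s(x_n)v+O(L\Lambda^{-4})\big).$$

Let $\vartheta_n$ be the angle between the lines $\mathbb RO_n$ and $\mathbb RO_{n+s}$. By (2.1), it is the angle between the identity and the adjoint action on $\mathfrak s$ of the element just computed. So $\vartheta_n\ge c|Y^{\mathfrak s}_s(x_n)v|-CL\Lambda^{-4}$, and (H2) yields
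$$\sum_{n<N}\vartheta_n^2\ge cN\Lambda^{-6}\ge c\Lambda t.\tag{5.2}$$

*Step 2: the noise contracts transversally to the line.* We have $g_n=e^{-\Xi_n}$, where $\Xi_nw=\operatorname{ad}(X_n)w-w\operatorname{ad}(X'_n)$ is skew-symmetric and Gaussian. Hence $P_n=\mathbb Eg_n$ is symmetric, and $0\le1-P_n\le C/t$.

The inequality $1-\cos\theta\ge\theta^2/2-\theta^4/24$ and the equivalence of Gaussian moments give
$$\langle w,(1-P_n)w\rangle\ge\tfrac14\,\mathbb E|\Xi_nw|^2.$$
Write $w=R_n(x)\hat wR_n(x')^{-1}$, and let $\xi$ have law $N(0,\lambda^2\mathrm{Id})$. Then
$$\mathbb E|\Xi_nw|^2=\tau\,\mathbb E|[\operatorname{ad}\xi,\hat w]|^2+(1-\tau)\,\mathbb E\big(|\operatorname{ad}(\xi)\hat w|^2+|\hat w\operatorname{ad}\xi|^2\big)\ge\tfrac12\,\mathbb E|[\operatorname{ad}\xi,\hat w]|^2.$$
Only scalars commute with $\operatorname{ad}\mathfrak s$. Therefore
$$\langle w,(1-P_n)w\rangle\ge\frac ct\operatorname{dist}(w,\mathbb RO_n)^2.\tag{5.3}$$

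*Step 3: conclusion.* Let $|w_0|=1$, $w_{n+1}=P_nw_n$ and $e_n=\langle w_n,(1-P_n)w_n\rangle$. Since $0\le P_n\le1$,
$$\sum_{n<2N}e_n\le1,\qquad|w_{n+1}-w_n|^2\le Ce_n/t.$$
Suppose that $|w_{2N}|^2\ge1/2$, so that the same holds for all earlier $w_n$. Compare $O_n$ with $w_n$, then $w_n$ with $w_{n+s}$, then $w_{n+s}$ with $O_{n+s}$. By (5.3),
$$\vartheta_n^2\le C\Big(te_n+te_{n+s}+\frac st\sum_{n\le k<n+s}e_k\Big).$$
Summing over $n<N$ gives $\sum\vartheta_n^2\le Ct$, which contradicts (5.2).

Thus $\|P_{2N-1}\cdots P_0\|\le2^{-1/2}$. The operator in the statement is the transpose of this product. ∎

## 6. Iteration

### 6.1. The first step

We prove Proposition 3.2(a). Let $j=J$ and $F=F_*$. Condition (H3) is trivially satisfied. Condition (H4) is empty, since $\rho\le2/K_J$ implies $\ell_\rho>t_J$.

For $A=A^0e^F$ and $a^0=(A^0)^{-1}dA^0$, we have
$$a=\operatorname{Ad}(e^{-F})a^0+\phi(\operatorname{ad}F)\,dF.$$
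The bound on $\nabla a$ follows from (2.5).

By (2.4), the points $x_m$ with $m<T$ are more than $1/K_*$ apart. So the pairs $(F(x_m),dF(x_m))$ are independent. Since $W$ is radial, $dF(x_m)$ is independent of $F(x_m)$, and its entries are independent with variance $\beta_0K_*^2$, where $\beta_0=-\partial_1^2W(0)>0$.

Consider the contribution of the first term of $a$ to $Y_n$. Apply Lemma 5.1 with
$$g_m=\operatorname{Ad}(A(x_m))^{-1},\qquad\ell=1,\qquad q=L^2.$$
This is allowed because $\|\mathbb Eg_m\|=\|\mathbb E\operatorname{Ad}(e^{-F(0)})\|<1$. The contribution is at most $L^Cb_0\sqrt n=o(K_*\sqrt n)$ w.o.p.

Conditionally on the values $F(x_m)$, the contribution of the second term is a sum of independent centred Gaussian vectors. It is at most $CLK_*\sqrt n$ w.o.p., which proves (H1).

Evaluate this second contribution on $e$, project it on $\mathfrak s$, and take it over an interval of length $s$. Its squared norm depends only on the variables of that interval, and has mean
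$$\beta_0K_*^2s\ \mathbb E\big|\phi(\operatorname{ad}F(0))|_{\mathfrak s}\big|^2.$$
Choose $D>0$ so that this is at least $4DK_*^2s$ for every $\mathfrak s$. Hoeffding's inequality, used as in Proposition 5.3, gives (H2). ∎

### 6.2. The inductive step

We prove Proposition 3.2(b). All estimates hold w.o.p. in the true model.

**Proof of (H1).** By (2.5), $|\nabla F|\le t^{-c}$ and $|\nabla^2F|\le t^{-c}K_*^2$. This gives the bound on $\nabla\tilde a$.

In (2.3), the second sum is at most $t^{-c}\sqrt n$, by Lemma 4.2(c). For the first sum, apply Proposition 5.2(a) to $y_n=R_{n-1}a(x_{n-1})$, with $B=\Lambda K_*$. We get $|\tilde Y_n|\le L^C\Lambda K_*\sqrt n$.

**Proof of (H2).** Apply Proposition 5.3 to the adjoint representation on $\mathfrak s$ and to $y_n=R_{n-1}a^{\mathfrak s}(x_{n-1})e$. The error is at most $K_*^2/\Lambda$.

To bound $\bar Q$ from below, cut $(0,s]$ independently at each bond with probability $1-\mu$. Then $\mu^{|n-n'|}$ is the probability that $n$ and $n'$ lie in the same piece. Hence
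$$\bar Q=\mathbb E\sum_{\text{pieces }I}\ \frac1{N_{j+1}s}\sum_{m<N_{j+1}}|y_{m+I}|^2.$$
Outside a negligible event, all pieces have length at most $S_j=L^2t$. Since $N_j$ divides $N_{j+1}$, (H2) applies to each piece. Thus $\bar Q\ge D(1+1/j)K_*^2(1-t^{-1})$.

By (2.1), (2.3) and Lemma 4.2(c), the root mean square of $s^{-1/2}|\tilde Y^{\mathfrak s}_s(x_m)e|$ differs from $\sqrt Q$ by at most $t^{-c}$. All these errors are much smaller than the available margin $DK_*^2/(j(j+1))$.

**Proof of (H3).** If $r^{-2}\ge t$, the new bound exceeds the trivial bound $n^2\dim\mathfrak g$.

Otherwise, we are in the setting of §5.3. Put $B^2=t^\varepsilon\max(r^{-2},t_J)$. By (H3), the sequence $O_m$ satisfies $|O_I|\le B|I|^{1/2}$ for $|I|\le t$. By Lemma 5.4, we may use Lemma 5.1 with $\ell=t$ and $q=\Lambda^8$. Arguing as in Proposition 5.2(a), we get in the white model
$$\Big|\sum_{m<n}g_0\cdots g_{m-1}O_m\Big|\le\Lambda^9B\sqrt n .$$
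This sum is $Z(y)$ for the array $y_{mm'}=\delta_{mm'}O_m\mathbf 1_{m<n}$. Its norm is at most $M^CB\sqrt n$, by Lemma 2.1(c) and (4.1).

Proposition 4.1 gives the bound $\Lambda^{10}B\sqrt n$ in the true model, after summing over the simple ideals. Finally, $\Lambda^{20}t_j^\varepsilon\le t_{j+1}^\varepsilon/4$.

**Proof of (H4) when $\ell_\rho\le t$.** Let $y$ be the array of (H4) for $A$, on $[0,s)^2$. By (2.2), the array for $\tilde A$ is $\tilde y$, with $\pi=\pi'=\operatorname{Ad}$. If $s\le t$, Lemma 4.2(b) gives $\|\tilde y\|\le L^C\|y\|$, which is enough.

Let $t<s\le t_{j+1}$. For a dyadic rectangle $I\times I'$, put
$$B_{kk'}(I,I')=\|y\|_{(I\cap I_k)\times(I'\cap I_{k'})}.$$
The norm of $y\mathbf 1_{I\times I'}$ on $I_k\times I_{k'}$ is at most $CL\,B_{kk'}(I,I')$. So Proposition 5.2(b) gives
$$|\tilde y_{I\times I'}|^2\le L^C\sum_{k,k'}B_{kk'}(I,I')^2+L^C\Big(\sum_{\rm close}B_{kk'}(I,I')\Big)^2.\tag{6.1}$$

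Fix the side lengths $n=|I|$ and $n'=|I'|$, and sum over the rectangles of this shape. By (H4) for $A$,
$$\sum_{I,I'}\sum_{k,k'}B_{kk'}(I,I')^2\le\sum_{k,k'}\|y\|^2_{I_k\times I_{k'}}\le\Lambda^2\rho^{2\varepsilon}s^2.$$
For the last term of (6.1) there are two cases.

- If $\min(n,n')\le t$, at most $CL^2$ close pairs meet the rectangle. By Cauchy–Schwarz, the last term of (6.1) is absorbed by the first.
- Otherwise, at most $CL^2\min(n,n')/t$ close pairs meet it, and each contributes at most $\Lambda\rho^\varepsilon t$. The last term of (6.1) is then at most $L^C\Lambda^2\rho^{2\varepsilon}nn'$, and these bounds add up to $L^C\Lambda^2\rho^{2\varepsilon}s^2$.

There are at most $CL^2$ shapes. Hence $\|\tilde y\|\le L^C\Lambda\rho^\varepsilon s\le\frac12\Lambda_{j+1}\rho^\varepsilon s$.

**Proof of (H4) when $t<\ell_\rho\le s\le t_{j+1}$.** Here $\rho<t^{-\kappa_0}$. By (4.2), the array is supported on a single diagonal. Along this diagonal, the two orbits are at a constant distance $r$, with $\rho/2\le r\le r_{j+1}$.

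We have just proved (H3) for $\tilde A$. Together with Lemma 2.1(c), it gives
$$\|\tilde y\|^2\le CL^2\,t_{j+1}^\varepsilon\max(\rho^{-2},t_J)\,s .$$
Since $\rho\le2/K_J$ and $\kappa_1<1/2$, we have $\max(\rho^{-2},t_J)\le\rho^{-1/\kappa_1}$. Also $t_{j+1}\le t^2\le\rho^{-8}$. By the choice of $\varepsilon$,
$$\|\tilde y\|^2\le\rho^{-9\varepsilon-1/\kappa_1}s\le\rho^{2\varepsilon}\ell_\rho\,s\le\rho^{2\varepsilon}s^2.$$
This completes the induction. ∎

## 7. Conclusion

### 7.1. Proof of Theorem 3.1

Let $A^{(J)}=A^0e^{F_*}$ and $A^{(j+1)}=A^{(j)}e^{F_j}$. These maps converge in $C^\infty$ to $A=A^0\mathbf B$. By Proposition 3.2, with probability at least $1-3/t_J$, every $A^{(j)}$ satisfies $(H_j)$. We work on this event.

**Spectral measures of trigonometric polynomials.** Fix a non-trivial irreducible $\pi$ and a non-zero trigonometric polynomial $f$ with values in $V_\pi$. Let $U_j$ be the operator $U_\pi$ of $A^{(j)}$, and let $\nu_j$ be the spectral measure of $f$ under $U_j$.

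Put $y_n=e^{-in\theta}U_j^nf(x)$. By (2.2), the corresponding sequence for $A^{(j+1)}$ is $\pi(h_n)^{-1}y_n$. Let
$$B_j=\sup_{x,\ \theta,\ n\le t_j}n^{-1/2}\Big|\sum_{m<n}y_m\Big|.$$
The constants in §§4–5 depend on $\pi$, but the exponents of $L$ do not. By the Borel–Cantelli lemma, almost surely Propositions 5.2(a) and 5.3 hold for this sequence for all large $j$, and for all $x,\theta,s$. The first of them gives $B_{j+1}\le L^CB_j$. So $B_j/\Lambda_j$ is bounded.

Let $\Phi_s$ be the Fejér kernel, so that
$$\Phi_s*\nu_j(\theta)=\frac1s\Big\|\sum_{n<s}e^{-in\theta}U_j^nf\Big\|_{L^2}^2.$$
Let $\mathcal P_j$ be the Poisson kernel with Fourier coefficients $\mu_j^{|n|}$, where $\mu_j$ is the number in (5.1) at step $j$. Integrating Proposition 5.3 over $x$, we get
$$\sup_\theta\big|\Phi_s*\nu_{j+1}-\Phi_s*\mathcal P_j*\nu_j\big|\le C/\Lambda_j\qquad(s\le S_{j+1}).$$
The Poisson kernel is a convex combination of Fejér kernels:
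$$\mathcal P_{j+1}=\sum_{s\ge1}(1-\mu_{j+1})^2\,s\,\mu_{j+1}^{s-1}\,\Phi_s .$$
The terms with $s>S_{j+1}$ contribute a negligible amount. So the functions $\varrho_j=\mathcal P_j*\nu_j$ satisfy
$$\sup|\varrho_{j+1}-\mathcal P_{j+1}*\varrho_j|\le C/\Lambda_j.$$
In particular, they are uniformly bounded.

Since $|\mathcal P_j'|\le Ct_j\mathcal P_j$, the function $\varrho_j$ is $Ct_j$-Lipschitz. Therefore
$$\sup|\mathcal P_{j+1}*\varrho_j-\varrho_j|\le C\,\frac{t_j\log t_{j+1}}{t_{j+1}}.$$
Both errors are summable, so $\varrho_j$ converges uniformly. The Fourier coefficients $\mu_j^{|n|}\langle U_j^nf,f\rangle$ of $\varrho_j$ converge to $\langle U_\pi^nf,f\rangle$. Hence the spectral measure $\nu_f$ of $f$ under $U_\pi$ has a continuous density.

**Smooth functions.** Almost surely, this holds for all $\pi$ and all trigonometric polynomials with rational coefficients in a fixed basis. Let $\mathbf e_k(x)=e^{2\pi ik\cdot x}$. We have
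$$U_\pi\,\mathbf e_k=e^{2\pi ik\cdot\alpha}\,\mathbf e_k\,U_\pi .\tag{7.1}$$
So multiplying $f$ by $\mathbf e_k$ translates $\nu_f$. The map $f\mapsto(\Phi_s*\nu_f(\theta))^{1/2}$ is a seminorm. It follows that
$$\sup_{s,\theta}\,(\Phi_s*\nu_f(\theta))^{1/2}\le C\sum_k|\hat f(k)|.$$
By approximation, $\Phi_s*\nu_f$ converges uniformly for every smooth $f$. This proves condition 2 of Definition 1.1.

**Diffusion.** Apply condition 2 to the complexified simple ideals and to $f=a(\cdot)e$. By (2.1), $Y_ne=\sum_{m<n}U_{\rm Ad}^mf$. Hence
$$\frac1n\int|\partial_eA_n|^2=\Phi_n*\nu_f(0)$$
converges. Its limit $\mathcal D(e)$ is a quadratic form in $e$.

Finally, fix $n$, integrate (H2) over $x$, and let $j\to\infty$. This gives
$$\frac1n\int|\partial_eA_n|^2\ge DK_*^2|e|^2\qquad\text{for every }n.$$
So $\mathcal D$ is positive definite. ∎

### 7.2. Proof of Theorem 1.2

The set of diffusive cocycles is Borel. Indeed, by §7.1, condition 2 is equivalent to the uniform convergence of countably many sequences of Fejér means.

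Given $\mathfrak m$ and $\eta$, choose $b_0$ such that $\|A\|_{C^2}\le b_0$ with $\mathfrak m$-probability at least $1-\eta/2$. Then choose $J$ as in Theorem 3.1, with $3/t_J\le\eta/2$. By Fubini's theorem, some realization $B$ of $\mathbf B$ has the required property.

Thus every probability measure charges a translate of the set of diffusive cocycles. To obtain the same statement within a given homotopy class, first translate $\mathfrak m$ so that it charges this class. ∎

### 7.3. Proof of Corollary 1.3

We assume that $\alpha$ satisfies a Diophantine condition $\operatorname{dist}(k\cdot\alpha,\mathbb Z)\ge c|k|^{-C}$. This is true almost everywhere.

By the Peter–Weyl theorem, the Koopman operator on $L^2(\mathbb T^d)^\perp$ is a direct sum of copies of the $U_\pi$, with $\pi$ non-trivial. Each $U_\pi$ has absolutely continuous spectrum. By (7.1), its multiplicity function is invariant under a dense group of rotations, so it is almost everywhere constant. Since there are infinitely many $\pi$, the spectrum is countable Lebesgue.

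In particular the cocycle is ergodic. An ergodic compact group extension of a uniquely ergodic system is uniquely ergodic [Fur81, Prop. 3.10]. The energy vanishes because $\|dA_n\|_{L^2}=O(\sqrt n)$.

Suppose now that the cocycle is almost reducible. We use the quantitative local theorem of [Kar16, chapter *Revisiting the local theory*], which is valid for any $d$. For a cocycle close enough to a constant, it provides numbers $N\to\infty$ and conjugations of $C^1$ norm at most $N^{C}$. These bring the cocycle within $C^1$ distance $O(N^{-p})$ of a constant, for every $p$.

It follows that $\|dA_n\|_{C^0}\le C'N^{C}+n\,O(N^{-p})$. For $n$ of order $N^{2C+1}$, this gives $\|dA_n\|_{L^2}^2/n\to0$, which contradicts condition 1. ∎

## Appendix. Proofs of the two elementary lemmas

**Proof of Lemma 2.1.** (a) For each pair $m<n$ there is exactly one dyadic $I'$ with $m\in I'_-$ and $n\in I'_+$. Hence
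$$\sum_{m<n}\beta(y_m,z_n)=\sum_{I'}\beta(y_{I'_-},z_{I'_+}).$$
Apply the Cauchy–Schwarz inequality. For arrays, use this decomposition in both indices.

(b) Let $I'\subset I$ be dyadic, with first point $p$. Then
$$\sum_{n\in I'}v_ny_n=v_p\,y_{I'}+\sum_{m<n\text{ in }I'}(v_{m+1}-v_m)\,y_n .$$
Decompose the last sum as in (a). The increments of $v$ telescope on each interval, so this sum is at most $H(l|I|)^{1/2}\|y\|_{I'}$. Now take the $\ell^2$ norm over $I'$, using $\sum_{I'}\|y\|_{I'}^2\le l\|y\|_I^2$.

An array is a sequence with values in a Hilbert space of sequences, so the estimate applies to each of its indices.

(c) The dyadic intervals of a given length cut the support into intervals, and so contribute at most $B^2n$. There are $l$ lengths. In the same way, the dyadic rectangles of a given shape cut a diagonal segment into intervals, and there are $l^2$ shapes. ∎

**Proof of Lemma 2.2.** For dyadic $I$, let $g_I=h_{\max I+1}h_{\min I}^{-1}$, so that $g_I=g_{I_+}g_{I_-}$. We claim that for $|I|\le\lambda^{-2}L^{-6}$,
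$$|\log g_I-X_I|\le C_1\lambda^2L^2|I|\log_2|I|.$$
For $L$ large, this bound implies $|\log g_I|\le2\lambda L|I|^{1/2}\le2L^{-2}$.

The claim is trivial for $|I|=1$. By the Baker–Campbell–Hausdorff formula, the error for $I$ is at most the sum of the errors for its halves, plus
$$C|\log g_{I_-}|\,|\log g_{I_+}|\le C_1\lambda^2L^2|I|.$$
The claim follows by induction.

For longer dyadic intervals, $\operatorname{dist}(g_I,1)\le\operatorname{diam}G\le C\lambda L^3|I|^{1/2}$. An arbitrary interval is a union of dyadic intervals, with at most two of each length. The triangle inequality concludes. ∎
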